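\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}

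\begin{document}

\begin{center}
{\Large\bf Asymptotics of weighted Hurwitz numbers in every genus,\\[4pt]
with any number of prescribed ramification profiles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Connected weighted Hurwitz numbers of fixed genus $g$, with any number of prescribed ramification profiles, are determined asymptotically as the degree $n$ tends to infinity. The profiles have bounded parts, each occurring with positive frequency. The weights may be simple, monotone, quantum or trivial. The trivial case includes the number of dessins d'enfants with a given passport. The answer is always $t_g\,A\,B^g\,n^{(5g-7-D)/2}e^{nS}$. Here $A,B,S$ are analytic functions of the $D$ independent frequencies and do not depend on $g$, while the $t_g$ are the universal constants of two-dimensional gravity. The 2D Toda hierarchy, which covers at most two profiles, is replaced by the Frobenius manifold of an orbifold line. A Perron--Frobenius idempotent of this manifold is used to continue the generating functions of all genera through their critical point.
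\end{abstract}

\section{Introduction: weighted branched coverings of large degree}

\subsection{From two prescribed branch points to many}

Guay-Paquet and Harnad \cite{GH} attached to each weight generating function $G(z)$ a weighted count of branched coverings of the sphere with two prescribed ramification profiles. They proved that these numbers are the coefficients of a 2D Toda $\tau$-function. Their framework contains the simple, monotone and quantum double Hurwitz numbers, and it led to the topological recursion for these numbers \cite{ACEH,BDKS}. Hurwitz's problem, however, concerns any number of profiles. From three profiles on, the character sum is no longer a hypergeometric $\tau$-function, and it says little about connected coverings of small genus.

Large degree asymptotics in fixed genus are known for rooted maps \cite{BC}, for constellations \cite{Ch}, and for Eulerian maps with prescribed vertex degrees \cite{BGH}. They are also known for simple Hurwitz numbers in which the prescribed profiles are fixed partitions completed by ones \cite{Zv,DYZ,Li}. In these results, at most one prescribed profile has a growing nontrivial part. Kazakov, Staudacher and Wynter \cite{KSW} solved a particular planar model with three profiles by large $N$ methods, and found the exponents of pure gravity.

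Here we obtain the asymptotics of the individual weighted Hurwitz numbers, in every genus, with any number of macroscopic profiles.

Several ingredients come from earlier work. Rossi \cite{Ro} expressed the Gromov--Witten potentials of orbifold curves through Hurwitz numbers. Di Francesco and Itzykson \cite{DI} extracted the exponent of pure gravity from the associativity equation of the projective plane. Perron--Frobenius eigenvalues in quantum cohomology are central to \cite{GGI}. Our combinatorial step adapts the submap argument of \cite{BGR} and the convex hull construction of \cite{Sc}.

\subsection{Weighted multiple Hurwitz numbers and their asymptotics}

We allow any product of the weight generating functions of \cite{GH} and their duals, with nonnegative summable parameters:
\begin{equation}
G(z)=e^{c_0z}\prod_{j\ge1}\frac{1+c_jz}{1-c'_jz}=\sum_{j\ge0}G_jz^j .
\end{equation}
Let $z_*\in(0,\infty]$ be the radius of convergence. If $G$ is not a polynomial, put $\deg G=\infty$.

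Let $\bmu=(\mu^{(1)},\dots,\mu^{(k)})$ be partitions of $n$, with $k\ge1$. A \emph{configuration} is a transitive factorization in $S_n$
\begin{equation}
\sigma_1\cdots\sigma_k\,(b'_1\,b_1)\cdots(b'_r\,b_r)=\mathrm{Id},\qquad b'_j<b_j,\quad b_1\le\dots\le b_r,
\end{equation}
in which $\sigma_i$ has cycle type $\mu^{(i)}$. Its weight is $\prod_{b=1}^nG_{j(b)}$, where $j(b)$ is the number of times $b$ occurs among $b_1,\dots,b_r$. Its genus is given by
\begin{equation}\label{RH}
2-2g=\sum_{i=1}^k\ell(\mu^{(i)})-(k-2)n-r .
\end{equation}
Let $H_{G,g}(\bmu)$ be the total weight of the configurations of genus $g$, divided by $n!$. For $k=2$ these are the connected versions of the numbers in \cite{GH}. For $G=1$ they count connected coverings with profiles $\bmu$ and no other branching, each divided by the order of its automorphism group.

Fix integers $a_1,\dots,a_k\ge2$, and assume that the parts of $\mu^{(i)}$ are at most $a_i$. Let $m^{(i)}_d$ be the number of parts of $\mu^{(i)}$ equal to $d$. For $x=(x^{(i)}_d)_{1\le d\le a_i}$ put
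\begin{equation}
\mathsf r(x)=\sum_{i,d}x^{(i)}_d-(k-2).
\end{equation}
The \emph{polytope of frequencies} $\PP$ is defined by $x^{(i)}_d>0$, by $\sum_dd\,x^{(i)}_d=1$ for each $i$, and by
\begin{equation}
0<\mathsf r(x)<\deg G\quad\text{if }G\ne1,\qquad\qquad \mathsf r(x)=0\quad\text{if }G=1 .
\end{equation}
The last condition is the one that \eqref{RH} imposes. We assume $\PP\neq\emptyset$ and put $D=\dim\PP$. Let $x(\bmu)$ be the orthogonal projection of $(m^{(i)}_d/n)$ onto the affine span of $\PP$. The projection has an effect only when $G=1$.

Finally, using intersection numbers of cotangent classes on the moduli spaces of curves, set
\begin{equation}
\mathsf b_0=-1,\qquad \mathsf b_g=\frac{\langle\tau_0^2\tau_2^{3g-1}\rangle_g}{(3g-1)!}\quad(g\geq1),\qquad
t_g=\frac{8^{1-g}\,\mathsf b_g}{2\,\Gamma\big(\frac{5g-1}2\big)} .
\end{equation}
Thus $t_0=2/\sqrt\pi$, $t_1=1/24$ and $t_2=7/(4320\sqrt\pi)$. These are the map constants of \cite{BC}.

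\begin{theorem}\label{main}
There are real-analytic functions $S$, $A>0$ and $B>0$ on $\PP$ such that, for every $g\ge0$, as $n\to\infty$,
\begin{equation}
H_{G,g}(\bmu)\sim t_g\,A(x)\,B(x)^g\;n^{(5g-7-D)/2}\;e^{nS(x)},\qquad x=x(\bmu).
\end{equation}
This holds uniformly for $x$ in compact subsets of $\PP$. When $G=1$, the profiles are required to satisfy \eqref{RH} with $r=0$.
\end{theorem}

The function $S$ is the Legendre transform of a growth rate. Give a part $d$ over the $i$th point a weight $p^{(i)}_d>0$, normalized by $p^{(i)}_{a_i}=1$, and let $p_{\bmu}$ be the product of the weights of all parts.

\begin{theorem}\label{summed}
There are positive real-analytic functions $\rho(p)$ and $K(p)$ such that, for every $g\ge0$,
\begin{equation}
\sum_{|\bmu|=n}H_{G,g}(\bmu)\,p_{\bmu}\sim\tfrac12\,t_g\,K^{1-g}\,n^{(5g-7)/2}\rho^{-n}.
\end{equation}
Moreover $S(x)=\min_p\big(-\log\rho(p)-\sum x^{(i)}_d\log p^{(i)}_d\big)$.
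\end{theorem}

\begin{corollary}
If $G\ne1$ and $g\geq1$, then in the regime of Theorem \ref{main}
\begin{equation}
\frac{H_{G,g-1}(\bmu)\,H_{G,g+1}(\bmu)}{H_{G,g}(\bmu)^2}\longrightarrow\frac{t_{g-1}t_{g+1}}{t_g^2},
\end{equation}
whatever the weights, the number of profiles and their frequencies.
\end{corollary}

Section \ref{sec:frob} finds a positive eigenvector in the quantum cohomology of an orbifold line, and an exact equation for its eigenvalue. Section \ref{sec:mix} uses local modifications of coverings to exclude complex dominant singularities. Section \ref{sec:fold} continues the generating functions along the flow of the eigenvector and proves both theorems. Section \ref{sec:ex} gives examples.

Throughout, $c$ and $C$ denote positive constants, and the index $i$ is dropped when only one branch point is involved. Since $\PP\ne\emptyset$,
\begin{equation}\label{hyp}
\chi:=2-\sum_i(1-1/a_i)<\deg G .
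\end{equation}

\section{Generating functions, periods and positivity}\label{sec:frob}

\subsection{The generating function as a Gromov--Witten potential}

With $G(z)$ replaced by $G(N+z)$ in the weights, and $Q=e^s$, define
\begin{equation}
F_g=\sum_{n\ge1}Q^n\sum_{|\bmu|=n}H_{G(N+\cdot),g}(\bmu)\,p_{\bmu}.
\end{equation}
Here all part sizes are allowed at first. After any differentiation we set $p_a=1$ and $p_d=0$ for $d>a$. Then $F_g$ is a function on the space $V$ of points $\bt=(N,p,s)$. Write $\partial_d=\partial/\partial p_d$, $e=\partial_N$ and $\omega=\partial_s$. To each branch point attach
\begin{equation}
P(\zeta)=\sum_{d=1}^ap_d\zeta^d,\qquad
W(\zeta)=N+P(\zeta)+\sum_{d\ge1}d\,(\partial_dF_0)\,\zeta^{-d},\qquad h_r=[\zeta^0]\,W^{r/a},
\end{equation}
with expansions at $\zeta=\infty$.

Choose $N_0>0$ with $N_0c_j<1$ for all $j\ge1$. Then $F_g$ is a series with nonnegative coefficients in $p_0:=N+N_0$, the $p_d$ and $Q$. A configuration is determined by a genus $g$ map with $O(n)$ edges, bounded decorations on the edges, and labels on the $n$ vertices that represent the sheets. So there are at most $C^nn!$ configurations, and $F_g$ converges for $-N_0<N<z_*$ and small $Q$. It follows that, near any point with such an $N$, the terms in which the exponent of $p_0$ exceeds $Cn$ form a convergent series, if $C$ is large.

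Let $\DD$ be the set of real points with $p_0,p_d>0$ near which $F_0$ converges. A \emph{ray} is a line on which $N$ and $p$ are fixed. By the preceding remark a ray meets $\DD$ in $s<s_c$, where $\rho=e^{s_c}$ is the radius of convergence in $Q$.

The metric
\begin{equation}
\eta=2\,dN\,ds+\sum_i[\zeta^0]\frac{(dP_i)^2}{\zeta P_i'}
\end{equation}
has flat coordinates $s$ and $h_{i,r}$, $0<r\le a_i$, where $h_{i,a_i}=N$ \cite{MT}. They identify $V$ with the orbifold cohomology of the line $\mathcal X$ with orbifold points of orders $a_1,\dots,a_k$. The unit is $e$, the point class is $\omega$, and $\eta$ is the Poincar\'e pairing. We write $\nabla$ for the gradient and the flat connection of $\eta$. The grading operator $\Theta$ is skew for $\eta$. Its eigenvalue is $\frac12$ on $\omega$, and $\frac12-\frac ra$ on $\partial/\partial h_r$.

Write $\log G(z)=\sum\gamma_jz^j/j!$. Let $\FF_g(\bt)$ be the genus $g$ descendant potential of $\mathcal X$ at $\bt+\sum\gamma_j\tau_j(\omega)$, and let $\langle\!\langle\cdots\rangle\!\rangle_g$ denote its derivatives there.

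\begin{proposition}\label{GW}
\emph{(i)} The series $\sum\hbar^{2g}F_g$ is the positive degree part of $\sum\hbar^{2g}\FF_g$, once $\log G$ is replaced in the latter by $\frac{\hbar\partial_z/2}{\sinh(\hbar\partial_z/2)}\log G$. In particular $\partial_s\FF_0=\frac12N^2+\partial_sF_0$.

\emph{(ii)} For $0<r\le a$ and $m\ge0$,
\[
h_{r+(m+1)a}=(\tfrac ra+1)\cdots(\tfrac ra+m+1)\,\langle\!\langle\tau_m(\nabla h_r)\rangle\!\rangle_0 .
\]
\end{proposition}

\begin{proof}
For $G=1$, part (i) is Rossi's formula \cite{Ro}. We use the following theorem of Milanov and Tseng \cite{MT}. For two orbifold points of coprime orders $a$ and $b$, the big quantum cohomology is the Frobenius manifold of Laurent polynomials $N+P(\zeta)+\bar P(Q/\zeta)$, with the flat coordinates above, and the logarithms of the roots are periods. The last statement says that the residues $h_r$ of this Laurent polynomial satisfy the topological recursion relations. By homogeneity they then satisfy (ii).

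By the string equation we may take $N=0$. Degenerate $\mathcal X$ to a smooth central line with $k$ caps, each cap containing one orbifold point. Apply the degeneration formula \cite{AF}, with the insertions $\gamma_j\tau_j(\omega)$ on the central line.

Consider a connected component over a cap, of genus $h$ and degree $d>0$, with $l$ contact points and only twisted primary insertions. Its virtual dimension is
\[
2h-2+l+d/a+\sum(1-\mathrm{age}).
\]
This vanishes only if $h=0$, $l=1$ and $d\le a$. So a cap simply gives each part $d\le a$ a weight $\hat p_d$, depending only on the coordinates of that cap, with $\hat p_a=1$.

On the central line we use the Gromov--Witten/Hurwitz correspondence \cite{OP}. The insertion $\sum\gamma_j\hbar^j\tau_j(\omega)$ multiplies the term of $\lambda$ in the Frobenius formula by
\[
\mathrm{const}+\sum_{(i,j)\in\lambda}\int_{-1/2}^{1/2}\log G\big(\hbar(j-i+y)\big)\,dy .
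\]
After the replacement in (i), the exponential of this is a constant times $\prod G(\hbar(j-i))$. That product is the eigenvalue of the Jucys--Murphy element which generates the weighted monotone paths \cite{GH}. Taking logarithms proves (i), with $\hat p$ in place of $p$.

For two points and $G=1$, computing $\partial_sF_0$ in both ways gives $\hat p_d\hat{\bar p}_d=p_d\bar p_d$. Choose $b>a$ prime to $a$ and $d$. Applied to the orders $(d,b)$, this identity gives $\hat{\bar p}_d=\bar p_d$. Applied to $(a,b)$, it then gives $\hat p_d=p_d$.

For (ii), put the extra insertion on the cap. In genus zero the degenerate curve is a tree. Each contact of order $d$ on the component carrying this insertion therefore contributes $d\,\partial_dF_0$. So the correlator is a polynomial in the $p_d$ and the $d\,\partial_dF_0$, and this polynomial depends only on $a$. In the case of two points and $G=1$ we have $d\,\partial_dF_0=Q^d\bar p_d$, and these are independent variables for $d\le b$. Taking $b$ large identifies the polynomial.
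\end{proof}

\subsection{The periods}

Define $\eta$-symmetric operators on $V$ by
\begin{equation}
\HH=\nabla\nabla\FF_0,\qquad \CC_X=\nabla_X\HH,\qquad \UU=\HH+[\HH,\Theta]+\chi\,\omega\otimes dN .
\end{equation}
For $G=1$, the operators $\CC_X$ and $\UU$ are quantum multiplication by $X$ and by the Euler field $E$. For general $G$, every genus zero two-point correlator at $\bt$ equals the same correlator for $G=1$ at the point $\HH e$ \cite{DW}. Hence $\UU$ and the $\CC_X$ always commute, and
\begin{equation}\label{dU}
d\UU=\CC+[\CC,\Theta].
\end{equation}

Let $\xi_{i,j}(w)$, $j\in\mathbf Z/a_i$, be the logarithms of the large roots of $W_i(\zeta)=w$. By Lagrange inversion they are the determinations of $\frac1a\log w-\sum_{r\ge1}h_rw^{-r/a}/r$. Let $\xi_i=\xi_{i,0}$ be the determination that is real for large positive $w$. Up to an imaginary constant, $\sum_j\xi_{i,j}$ equals
\begin{equation}\label{L}
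L(w)=\log(w-N)-\sum_{m\ge1}\frac{M_m}{m\,(w-N)^m},\qquad M_m=[\zeta^0](W_i-N)^m .
\end{equation}
By Proposition \ref{GW}(ii), $L$ does not depend on $i$.

The gradients $\nabla h_r$ are two-point correlators. The topological recursion relations and homogeneity therefore show that $I=\nabla\xi_{i,j}$ solves the period equations \cite{Du}
\begin{equation}\label{GM}
dI=-\CC\,\partial_wI,\qquad(\UU-w)\,\partial_wI=(\Theta+\tfrac12)I .
\end{equation}
So does $I=\nabla s=e$. The second equation has a regular singular point at infinity, so $\nabla L$ converges for large $w$, locally uniformly on $\DD$. Coefficientwise, $(d\,\partial_dF_0)^a\le M_{d+a}\le\partial_sM_{d+a}$. Hence $W$ converges for large $\zeta$.

The pairing $(I,I')=\eta(I,(\UU-w)I')$ of two solutions is independent of $w$ and nondegenerate. Put
\begin{equation}\label{phi}
\phi^\circ=\sum_i\xi_i-(k-2)L-s,\qquad \phi=\phi^\circ-\log G(w).
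\end{equation}
These two functions have the same gradient, which we write $\nabla\phi$.

\begin{lemma}\label{gram}
The solutions $e$ and $\nabla\xi_{i,j}$, $j\ne0$, span a hyperplane. Its orthogonal complement is spanned by $\nabla\phi$, and $(\nabla\phi,\nabla\phi)=-2$.
\end{lemma}

\begin{proof}
We may assume $G=1$. Independence is clear from the terms $\nabla h_rw^{-r/a}$ with $r<a$. We have $\eta(\nabla h_r,\nabla h_{a-r})=r(a-r)/a$, so taking constant terms at $w=\infty$ gives
\[
(\nabla\xi_{i,j},\nabla\xi_{i',j'})=\delta_{ii'}(1/a_i-\delta_{jj'}).
\]
Also $(e,\nabla\xi_{i,j})=(E+w\partial_w)\xi_{i,j}=1/a_i$ and $(e,e)=\chi$. The lemma follows by substitution.
\end{proof}

\subsection{The Perron--Frobenius eigenvector}

\begin{lemma}\label{PF}
On $\DD$, the matrix of $\CC_\omega$ in the basis $e,\omega,\partial_d^{(i)}$ $(d<a_i)$ is nonnegative and irreducible.
\end{lemma}

\begin{proof}
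For a function $f$, put $B_f=\sum_j(\partial_jf)\zeta^{-j}$. The part of $\nabla f$ at one branch point, regarded as a variation of $P$, is $(\zeta P'B_f)_{>0}$. Its covariant derivative along $Y$ is $(\zeta P'\,YB_f-\zeta B_f'\,YP)_{>0}$. Indeed this expression obeys the Leibniz rule, and it vanishes for $B_f=P^{r/a-1}$, that is, for the flat coordinates. Therefore
\begin{equation}\label{hess}
\nabla_Y\nabla f=Y(\partial_sf)\,e+Y(\partial_Nf)\,\omega+\sum_i\sum_{d,j\ge1}\big[(d+j)\,p_{d+j}\,Y(\partial_jf)+j\,(\partial_jf)\,Y(p_{d+j})\big]\partial_d .
\end{equation}
Taking $f=\partial_s\FF_0$ proves nonnegativity. The term $Q\,G(N)\prod_ip_1^{(i)}$ of $F_0$ makes the entries $e\to\omega\to\partial_{a-1}\to\dots\to\partial_1\to e$ positive at each branch point.
\end{proof}

Let $\psi$ be the positive eigenvector of $\CC_\omega$. Then $\eta(\psi,\cdot)$ is the positive left eigenvector, so we can normalize $\eta(\psi,\psi)=1$. Since the eigenvalue is simple, $\psi$ is an eigenvector of $\UU$ and of every $\CC_X$. Write $\UU\psi=u\psi$. By \eqref{dU}, $\CC_X\psi=du(X)\psi$. In particular the Perron--Frobenius eigenvalue is $\partial_su$. The symmetry of third derivatives now gives a function $\kappa>0$ with
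\begin{equation}\label{Z}
\eta(\psi,\cdot)=\kappa\,du,\qquad Z:=\kappa\psi,\qquad \CC_Z=\Pi:=\psi\,\eta(\psi,\cdot).
\end{equation}
The flow of $Z$ strictly increases $N$, $s$ and every $p_d$. Let $u_j$ denote the eigenvalues of $\UU$ on $\psi^\perp$.

\begin{lemma}\label{eig}
\emph{(i)} $Zu=1$, and the $u_j$ are constant along the flow of $Z$.

\emph{(ii)} Along a ray, $|\partial_su_j|\le\partial_su$, and $\re u_j-u$ is strictly decreasing.

\emph{(iii)} $u=\min_{\zeta>0}W_i(\zeta)$ for every $i$. The function $L$ is holomorphic for $\re w>u$, jointly with $\bt$, and $\nabla L$ is singular at $w=u$.
\end{lemma}

\begin{proof}
The projector onto a generalized eigenspace of $\UU$ in $\psi^\perp$ commutes with $\CC_X$. By \eqref{dU}, the derivative $Xu_j$ is therefore an average of eigenvalues of $\CC_X$ on $\psi^\perp$, outside a discrete set on the curve considered. Taking $X=Z$ and $X=\omega$ gives (i) and (ii).

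Let $u'=\min W$. Then $\limsup M_m^{1/m}=u'-N$. For Laurent polynomials this is the saddle point estimate, and the general case follows by truncation. Let $u''-N=\limsup(\partial_sM_m)^{1/m}$. By Pringsheim's theorem $\partial_sL$ is singular at $u''$, so by \eqref{GM} $u''$ is an eigenvalue of $\UU$.

Along the flow of $Z$ the function $u'$ strictly increases, and $u'(\bt)\le u''(\bt)\le u'(\bt')$ whenever $\bt'$ comes after $\bt$. So $u''$ strictly increases too. By (i), $u''=u$ at all but finitely many times. Monotonicity then gives $u'=u''=u$ everywhere. Holomorphy of $L$ follows from \eqref{L} and the continuity of $u$.
\end{proof}

For $\re w>u$, choose $\varrho>0$ with $W(\varrho)<\re w$. Then $\re(w-W)>0$ on $|\zeta|=\varrho$. So $W-w$ has exactly $a$ zeros outside this circle, and they are the continuations of the large roots. For real $w>u$, the root $e^{\xi_i(w)}$ is the largest positive one. It tends to the minimum point of $W_i$ as $w\downarrow u$.

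\subsection{The edge equation}

The eigenvalue $u$ can collide with the $u_j$. The next lemma shows that $\nabla\phi$ is unaffected by such collisions.

\begin{lemma}\label{odd}
Fix a ray and a finite $s_0\le s_c$, and suppose that $u_0=\lim_{s\uparrow s_0}u$ is finite. There is a disc $\Delta$ centred at $u_0$ such that, near each point of the ray with $s$ slightly less than $s_0$, the function $(w-u)^{1/2}\nabla\phi$ is holomorphic on $\Delta$. Its value at $w=u$ is $\pm\sqrt2\,\psi$.
\end{lemma}

\begin{proof}
We first separate the positive root from the other large roots. As $s\uparrow s_0$, the series $W$ increases to a series $W_0$ with $\min W_0\le u_0$. Let $\zeta_0$ be the largest positive root of $W_0=u_0$.

For $w>u_0$, apply the Wiener--Hopf factorization \cite[Ch.~XII]{Fe} to the random walk with step generating function $(W_0-N)/(w-N)$. It shows that the $a$ large roots of $W_0=w$ are the zeros of a polynomial $1-\sum_{d=1}^a\alpha_d\zeta^d$, whose coefficients $\alpha_d\ge0$ give the ascending ladder height distribution. As $w\downarrow u_0$ these roots stay away from $0$ and $\infty$. The limiting polynomial has the same form, so $\zeta_0$ is a simple zero of it. Since $p_1>0$, no other point of $|\zeta|=\zeta_0$ solves $W_0=u_0$. Thus $W_0-u_0$ has exactly $a-1$ zeros in $|\zeta|>\zeta_0$.

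Choose $\varrho>\zeta_0$ smaller than their moduli. For $s$ close to $s_0$, the series $W$ converges on $|\zeta|\ge\varrho$, also at nearby $\bt$. Indeed the continuity of $u$ keeps the minimum point of $W$ below $\varrho$ when the coordinates are slightly increased. By Rouch\'e's theorem, for $w$ in a small disc $\Delta$ the function $W-w$ has exactly $a-1$ zeros in $|\zeta|>\varrho$. They are the $e^{\xi_{i,j}}$ with $j\ne0$. So $L-\xi_i$, and hence $\phi^\circ-2L$, is holomorphic on $\Delta$, jointly with $\bt$.

By Lemma \ref{eig}(ii) the $u_j$ converge as $s\uparrow s_0$, and those converging to $u_0$ satisfy $\re u_j>u$. Shrink $\Delta$ to exclude the others. Then $u$ is a simple eigenvalue, and $\nabla\phi$ is holomorphic on $\Delta\cap\{\re w>u\}$. This convex set contains all other singular points of \eqref{GM} in $\Delta$.

At $w=u$ the residue of \eqref{GM} is $-\Pi(\Theta+\frac12)$, which has rank one and trace $-\frac12$. So the holomorphic solutions form a hyperplane, and there is one odd solution $(w-u)^{-1/2}(\psi+\cdots)$, with self-pairing $-1$. The monodromy around $u$ permutes the $\nabla\xi_{i,j}$, $j\ne0$. By Lemma \ref{gram} it therefore sends $\nabla\phi$ to $\pm\nabla\phi$. It fixes $\nabla\phi-2\nabla L$, but not $\nabla L$, which is singular. Hence $\nabla\phi$ is odd, and Lemma \ref{gram} gives its normalization.
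\end{proof}

\begin{proposition}\label{edge}
On $\DD$ we have $u<z_*$, and the \emph{edge equation} $\phi(u)=0$ holds. On a ray with $N=0$, the following statements hold.

\emph{(i)} For all $x\ge0$ with $\sum_dd\,x_d^{(i)}=1$,
\begin{equation}\label{bound}
s+\sum_{i,d}x^{(i)}_d\log p^{(i)}_d\le\mathsf r(x)\log u-\log G(u)+k\log2 .
\end{equation}

\emph{(ii)} $s_c<\infty$, and $u_c:=\lim_{s\uparrow s_c}u<z_*$.

\emph{(iii)} There is a disc $\Delta$ centred at $u_c$ such that, near each point of the ray with $s$ close to $s_c$, and with $I=\nabla\phi$,
\begin{equation}\label{contour}
\Pi=\frac1{4\pi i}\oint_{\partial\Delta}I\,\eta(I,\cdot)\,dw,\qquad
\kappa\psi=\frac1{4\pi i}\oint_{\partial\Delta}\phi\,\partial_wI\,dw .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{odd} with $s_0<s_c$. That a function given on $\partial\Delta$ extends holomorphically inside is an analytic condition on $\bt$. So the conclusion of the lemma holds in a full neighbourhood of each point of $\DD$.

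There the closed form $d_{\bt}\phi^\circ$ is holomorphic and odd in the coordinate $(w-u)^{1/2}$, so it has an odd primitive. Hence
\begin{equation}\label{local}
\phi^\circ=f(w)+(w-u)^{1/2}\cdot(\text{holomorphic}),
\end{equation}
with $f$ locally independent of $\bt$. Evaluating at a nearby point with smaller $u$ shows that $f$ is holomorphic. Thus $\phi^\circ(u)$ is real-analytic on $\DD$, and constant along the level curves of $u$.

Let $s\to-\infty$, and put $\tilde Q=Q\,G(N)\prod_ip_1^{(i)}$. Since $\partial_dF_0=O((CQ)^d)$, we have $W-N\sim p_1\zeta+\tilde Q/(p_1\zeta)$ on the scale $\zeta\asymp\tilde Q^{1/2}$. So $u\to N$ and $e^{\xi_i(u)}\sim\tilde Q^{1/2}/p_1^{(i)}$. The other large roots tend to the nonzero roots of $P$, whence $e^{L(u)}\sim\tilde Q^{1/2}$. Therefore $\phi^\circ(u)\to\log G(N)$. Following the level curves of $u$ in the $(N,s)$ plane gives $\phi^\circ(u)=\log G(u)$ for small $Q$. This identity persists by analytic continuation. It prevents $u$ from reaching $z_*$, where $G$ has a pole if $z_*<\infty$.

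(i) By \eqref{L}, $L(w)\le\log w$. Also $L(w)$ is the mean of $\log|w-W(\varrho e^{i\theta})|$ when $W(\varrho)<w$. The quantity $\re(w-W)/w$ is a convex combination of $1$ and the functions $1-\cos j\theta$, $j\ne0$, whose logarithms have mean $-\log2$. By concavity, $L(w)\ge\log(w/2)$. Finally $p_de^{d\xi_i(u)}\le u$. Multiply the logarithm of this inequality by $x_d^{(i)}$, sum over $i$ and $d$, and use $\phi(u)=0$.

(ii) Take $x^{(i)}_{a_i}=1/a_i$, so that $\mathsf r(x)=\chi$. By \eqref{hyp}, the right side of \eqref{bound} tends to $-\infty$ as $u\to z_*$. Since $u$ is positive and increasing, both claims follow.

(iii) Apply Lemma \ref{odd} with $s_0=s_c$, and suppose that its conclusion holds for $s\ge s_1$. Shrink $\Delta$ so that $\re w>u(s_1)$ and $\log G$ is holomorphic on its closure. The formula
\[
\phi(w;s)=\phi(w;s_1)+\int_{s_1}^s\eta(\omega,I(w;s'))\,ds'
\]
continues $\phi$ to $\Delta\setminus(-\infty,u]$. At a point $w=u(s_2)$ of the cut, the first term and the integral up to $s_2$ cancel, by the edge equation. The remaining integral has opposite signs on the two sides of the cut. With \eqref{local}, this shows that $(w-u)^{-1/2}\phi$ is holomorphic on $\Delta$. The same argument applies on nearby rays. By \eqref{Z}, the leading terms are
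\[
\phi\sim\pm2\sqrt2\,\kappa\,(w-u)^{1/2},\qquad I\sim\mp\sqrt2\,\psi\,(w-u)^{-1/2}.
\]
Now \eqref{contour} is the residue theorem.
\end{proof}

\section{Local modifications of coverings}\label{sec:mix}

In this section $N=0$, and $p>0$ is fixed. Let $\LL$ be the lattice of integer vectors $\bv=(m_d^{(i)})$ such that $n=\sum_dd\,m^{(i)}_d$ is independent of $i$. If $G=1$ we also require $\sum m_d^{(i)}=(k-2)n$. The monomial of $\bv$ is $Q^n\prod p_d^{m_d}$.

\begin{proposition}\label{mix}
Suppose that $F_g$ converges for $|Q|<\rho$. There are $c>0$ and a finite generating set of $\LL$ with the following properties.

\emph{(i)} The terms of $F_g$ in which $m^{(i)}_d<cn$ for some $d<a_i$ form a series that converges beyond $\rho$.

\emph{(ii)} Let $\vartheta$ be the argument, at a complex point $(p',Q')$, of the monomial of one of the generators. Then $F_g$ continues holomorphically to the region where $\big|\log|Q'/\rho|\big|$ and all $\big|\log|p'_d/p_d|\big|$ are less than $c(1-\cos\vartheta)$.
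\end{proposition}

\subsection{Pendant configurations (proof of Proposition \ref{mix} for $\deg G\ge2$)}

Replace the factor $1/n!$ by integration over labels $0<z_1<\dots<z_n<1$ of the sheets. For $1\le d\le a_i$, let $\sB$ be a planar configuration of degree $d$ in which $\sigma_i$ is a $d$-cycle, the other $\sigma$'s are trivial, and the transpositions are strictly monotone. The vectors of these configurations generate $\LL$.

A \emph{pendant copy} of $\sB$ is a set of sheets that carries an order-isomorphic copy of $\sB$, and is joined to the rest only by a factor $(b'\,b)^2$, where $b$ is its smallest sheet and $b'<b$. Distinct pendant copies are disjoint. Otherwise each would contain the sheet $b'$ of the other, and each would have the smaller minimum.

Removing all pendant copies leaves a \emph{core}, which is a configuration of the same genus. Conversely, copies may be attached to a core at will, provided each pendant copy of the core receives at least one. Attaching a copy at a sheet with label $z$ has total weight $\beta(1-z)^d$, where $\beta$ is $G_2G_1^{d-1}/d!$ times the monomial of $\sB$. So $F_g$ is a sum over cores, with the extra factor
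\[
\prod_{b}e^{\beta(1-z_b)^d}\prod_{T}\Big(e^{\beta\sum_{b\in T}(1-z_b)^d}-1\Big).
\]
Here $T$ runs over the pendant copies of the core, and the first product runs over its other sheets.

For cores of degree $n$, the labellings with more than half of the labels above $1-\varepsilon$ have relative volume at most $2^n\varepsilon^{n/2}$. For small $\varepsilon$ their contribution converges well beyond $\rho$. For the other labellings, replacing $|\beta|$ by $\zeta|\beta|$, with $|\zeta|\le1$, multiplies the modulus of the product by at most $e^{-cn(1-\re\zeta)}$. Changing the moduli of the variables by factors $e^{\pm\delta}$ changes each term by at most a factor $e^{C\delta n}$. Taking $\zeta=e^{i\vartheta}$ proves (ii). Taking $\zeta=\frac12$ shows that the series with a factor $\frac12$ per pendant copy converges beyond $\rho$, which proves (i). \qed

\subsection{Grafting (proof of Proposition \ref{mix} for $\deg G\le1$)}

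The configurations are now branched coverings. If $\deg G=1$, they have one extra \emph{free} branch point with arbitrary profile \cite{GH}. Suppose that two coverings contain simple arcs with the same projection, ending over branch points. We may slit both arcs and glue crosswise. This \emph{grafting} adds the ramification indices at each end. If the second covering is planar, it preserves the genus of the first.

A \emph{switch} is a pair $(\sA,\sB)$ of pieces of covering with the same boundary, where $\sA$ is a neighbourhood of such an arc and $\sB$ results from it by grafting a planar covering. Both must respect the bounds $a_i$. The \emph{vector} of the switch is the change in $(m_d^{(i)})$.

\begin{lemma}\label{sites}
There are finitely many switches whose vectors generate $\LL$, and whose pieces $\sA$ contain, between them, every index $d<a_i$ over every point $i$. For each switch, every covering of genus $g$ and large degree $n$ has at least $cn$ disjoint places where a modification of bounded size creates a copy of $\sA$, preserving the genus and the bounds.
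\end{lemma}

\begin{proof}
Let $G=1$, so that $\chi<0$. Realize the base as the double $\mathbf H/\Gamma$ of a hyperbolic polygon with angles $\pi/a_i$. A covering inherits a metric with angle $2\pi d/a_i$ at a point of index $d$. Call this point a cone point if $d<a_i$.

\emph{Models.} Let $\gamma$ be a segment between vertices of the tiling of $\mathbf H$, of types $i$ and $j$. Intersect the two sectors with apexes at its ends, bisected by $\gamma$, with angles $2\pi d/a_i$ and $2\pi d'/a_j$. Glue the two sides of each sector by the corresponding rotation in $\Gamma$. The two discarded wedges have disjoint closures in $\overline{\mathbf H}$ if $\gamma$ is longer than some $L_0$, or if $(d,d')=(a_i-1,a_j-1)$. In either case we get a plane $O(\gamma;d,d')$ with two cone points, which covers the base and contains a half-plane.

\emph{Closing up.} Two such planes can be combined. A high power of a suitable hyperbolic element of $\Gamma$ moves the wedges of the second, together with any given compact set, into a half-plane of the first. We then discard all four wedges.

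Every ideal point of the resulting plane has arbitrarily small neighbourhoods that are half-planes bounded by mirrors of the tiling. Remove finitely many of these, covering the ideal circle. What remains is a compact disc, made of tiles, with boundary angles at most $\pi$. Its double is a planar covering with indices at most $a_i$. Thus any compact parts of the two planes embed disjointly in one such covering.

\emph{Places.} By \eqref{RH} there are at least $|\chi|n+2-2g$ cone points. List them along a tour of a spanning tree of the tiles, and cut the list into blocks of a large fixed size. At least half of the blocks have bounded diameter, and each block contains two points at distance greater than $L_0$. A shortest path $\gamma$ between them is simple, and its interior avoids the cone points, because their angles are less than $2\pi$. This gives $cn$ disjoint arcs, of finitely many types. Along each we can graft a planar covering that contains both the arc of $O(\gamma;1,1)$ and a given compact part of any model.

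\emph{Switches.} For each $i$, fix a long segment $\gamma$ with both ends of type $i$, and a planar covering containing the arc of $O(\gamma;1,1)$. Graft it into $O(\gamma;d,1)$, for each $d<a_i$. If a character is trivial on the resulting vectors, its phase on a part $d$ is an affine function of $d$. It then depends only on $(\ell_1,\dots,\ell_k;n)$, where $\ell_i=\sum_dm_d^{(i)}$.

Next let $\gamma$ be a side or diagonal of the polygon, joining vertices $i\ne j$, and graft the one-sheeted covering into $O(\gamma;a_i-1,a_j-1)$. This adds $1$ to $n$ and to each $\ell_l$ with $l\ne i,j$. As $k\ge3$, these changes generate the lattice $\sum\ell_i=(k-2)n$. This settles the case $G=1$.

Now let $\deg G=1$. By \eqref{hyp}, either $k\ge3$, or $k=2$ and, say, $a_2\ge3$. Take a point of index $d\ge2$ over the first branch point. Slit along two consecutive lifts of an arc from there to the free point, and glue in the double covering branched at the first two points. The genus is unchanged, and the index $d$ is replaced by the indices $d$ and $2$. So a non-maximal index is present, or can be created, near any sheet.

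At a non-maximal index over the $i$th point, we can graft, along an arc to the free point, any planar covering with an index $1$ over the $i$th point. Repeated grafting of single sheets produces every index over every point. As switches, take the grafting of a single sheet at each index $d<a_i$. Their vectors generate the part of $\LL$ that preserves the number of points over the free branch point. One more switch changes this number by $1$: graft the above double covering with a single sheet already attached to it.
\end{proof}

We now prove Proposition \ref{mix}, starting as in \cite{BGR}. Fix a switch, and let $w_n$ be the total weight of the coverings of degree $n$ with at most $\delta n$ copies of $\sA$. Modify such a covering at $m=\lfloor\delta n\rfloor$ of its $cn$ places. The result has degree at most $n+Cm$ and at most $Cm$ copies of $\sA$, so it arises in at most $C^m$ ways. Hence
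\[
w_n\binom{cn}{m}\le C^m\rho^{-n}e^{o(n)},
\]
with $C$ independent of $\delta$. For small $\delta$, the series $\sum w_nQ^n$ therefore converges beyond $\rho$. This proves (i).

For (ii), let $\nu$ be the number of embeddings of $\sA$ or $\sB$ in a covering. Select each embedding independently with probability $\frac12$. This writes $F_g$ as a sum over coverings with a selection, with an extra weight $2^{-\nu}$. Call a selected copy \emph{isolated} if its distance from all other selected copies exceeds a large constant.

Switching isolated copies does not change which copies are isolated, so it divides the terms into classes. No copy meets two isolated ones, so $\nu$ changes additively. The sum over a class with $m$ isolated copies is therefore a monomial times $m$ factors $1+\beta_j\mathbf z$. Here $\mathbf z$ is the monomial of the switch, and the $\beta_j$ lie in a finite set of positive numbers. By the first step and the independence of the selection, the classes with $m<cn$ converge absolutely beyond $\rho$. Every other class gains a factor $e^{-cn(1-\cos\vartheta)}$. This proves (ii). \qed

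\section{The critical point}\label{sec:fold}

Fix a ray with $N=0$, and let $\bt_c$ be its endpoint $s=s_c$. By Proposition \ref{mix}(i), $\FF_0$ is a function holomorphic near $\bt_c$ plus a series $\sum he^{\ell}$, where $h>0$ and
\begin{equation}\label{terms}
\ell=ns+m_0\log p_0+\sum_i\sum_{d<a_i}m^{(i)}_d\log p^{(i)}_d,\qquad m_0\le Cn,\quad cn\le m^{(i)}_d\le n .
\end{equation}
Put $\Sigma_j=\sum n^jhe^\ell$. Near the end of the ray, the derivatives of $\FF_0$ of order $j$ are $O(\Sigma_j)$.

\subsection{Continuation along the Perron--Frobenius flow}

By \eqref{hess}, the diagonal entry of $\CC_\omega$ at $\partial_1$ is at least $\partial_1\partial_{a-1}\partial_sF_0\ge c\Sigma_3$. The Perron--Frobenius eigenvalue is at least this entry. So, along the ray,
\begin{equation}\label{dom}
\|\CC\|=O(\partial_su).
\end{equation}
Since $u_c<\infty$, the norm $\|\CC\|$ is integrable up to $s_c$. In particular $\Sigma_2$ is bounded.

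Let $\Delta$ be the disc of Proposition \ref{edge}(iii), chosen so that no limiting eigenvalue of $\UU$ lies on $\partial\Delta$. Let $w_0$ be its rightmost point, and put
\[
y(\bt)=\big(\bt,\ \HH,\ J,\ \phi|_{\partial\Delta}\big),\qquad J=I(w_0).
\]
The last component lies in the Banach space of continuous functions on $\partial\Delta$ cut at $w_0$. By \eqref{GM} and Gronwall's inequality, $y$ has a limit $y_c$ along the ray.

For an arbitrary $y$ near $y_c$, define $I$ on $\partial\Delta$ by solving the second equation of \eqref{GM} with $I(w_0)=J$. Define $\Pi$ and $\kappa\psi$ by \eqref{contour}. Then
\begin{equation}\label{flow}
Z\bt=\kappa\psi,\qquad Z\HH=\Pi,\qquad ZJ=-\Pi\,\partial_wI(w_0),\qquad Z\phi=\eta(I,\kappa\psi)
\end{equation}
is a holomorphic vector field near $y_c$. It is tangent to the graph of $\bt\mapsto y(\bt)$, where it lifts the field \eqref{Z}. In particular $\Pi$, and hence $\psi$, converges along the ray. By \eqref{Z} and \eqref{dom},
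\begin{equation}
\varpi:=\eta(\psi,\omega)\ge c .
\end{equation}
The limit of $\psi$ is nonnegative. It is not a multiple of $e$, because $\eta(e,e)=0$. By \eqref{terms} we therefore have, at real points of the graph near $y_c$,
\begin{equation}\label{trans}
d\ell(\psi)\ge cn .
\end{equation}

\begin{lemma}\label{cont}
There is a complex manifold $\MM$ of dimension $\dim V$, tangent to $Z$, which contains $y_c$ and contains the graph near each point of the ray close to $\bt_c$. The backward orbit of $y_c$ in $\MM$ reaches the graph over $\DD$.
\end{lemma}

\begin{proof}
Flow backwards for a small fixed time $\delta$ from the points of the ray. All the coordinates $N,p,s$ decrease, so these orbits remain in the graph over $\DD$. They converge to the backward orbit of $y_c$, on which $\kappa\ge0$.

Suppose that $\kappa$ vanishes on this whole orbit. Then the endpoints tend to $\bt_c$ from below. By dominated convergence, the values of $\alpha:=\partial_s^2F_0$ there tend to $\alpha(\bt_c)$. This contradicts $Z\alpha=\eta(\omega,\Pi\omega)=\varpi^2\ge c$.

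By \eqref{trans}, each $\ell$ therefore decreases by at least a fixed multiple of $n$ along the limiting orbit. So its endpoint lies over $\DD$. Let $\MM$ be the union of the images, under the forward flow, of the graph near this endpoint.
\end{proof}

On $\MM$ the objects $\CC=d\HH$, $\psi$, $u=\tr(\Pi\,\UU)$ and $\kappa$ are holomorphic, and the identities between them persist. Only the projection $\bt:\MM\to V$ can degenerate.

\subsection{The singularity in genus zero}

\begin{proposition}\label{fold}
At $y_c$ we have $\kappa=0$ and $\kappa':=Z\kappa<0$. The differential $d\bt$ has kernel $\mathbf CZ$ and image $\psi^\perp$.
\end{proposition}

\begin{proof}
Along the ray, \eqref{GM} gives $|dy(X)|\le C(|X|+\|\CC_X\|)$. If $\kappa(y_c)\ne0$, then $\partial_su=\varpi/\kappa$ is bounded, and so is $\CC$ by \eqref{dom}. Then $d\bt$ is invertible at $y_c$, and $F_0$ continues past $s_c$. This contradicts Pringsheim's theorem. So $\kappa(y_c)=0$, and $Z$ lies in the kernel.

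Let $X\perp\psi$ be a bounded real vector at a point of the ray. Then $\CC_X\psi=0$, so
\[
0=\eta(X,\CC_X\psi)=\sum he^\ell\,d\ell(\psi)\,d\ell(X)^2+O(\Sigma_2).
\]
By \eqref{trans}, the sum $\sum he^\ell n\,d\ell(X)^2$ is bounded. By the Cauchy--Schwarz inequality, $\CC_X$ is bounded on $\psi^\perp$, and hence bounded. So $X$ has a bounded lift to $\MM$, and the image of $d\bt$ at $y_c$ contains $\psi^\perp$. This proves the last assertion.

Since $\varpi\ne0$, the function $\alpha$ and the flat coordinates other than $s$ are coordinates on $\MM$ at $y_c$. Write $s=\mathsf s(\alpha,\dots)$. At $y_c$ we have $Z=\varpi^2\partial_\alpha$, and \eqref{Z} gives
\begin{equation}\label{ds}
d(\partial_\alpha\mathsf s)=\varpi^{-3}d\kappa .
\end{equation}

We claim that $d\kappa\ne0$. The Lie derivative along $Z$ of the identity $\eta(\psi,d\bt)=\kappa\,du$ is
\[
d\kappa=\kappa'\,du-\eta(Z\psi,d\bt).
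\]
If $d\kappa=0$, then $Z\psi$ is orthogonal to $\psi^\perp$. It is also orthogonal to $\psi$, so it vanishes. But differentiating $\UU\psi=u\psi$ gives $(\UU-u)Z\psi=\Theta\psi$. Thus $\Theta\psi=0$, which contradicts $\varpi\neq0$.

Finally we use convexity. On the ray, for real $X$,
\[
\Hess\alpha(X,X)=\sum he^\ell n^2d\ell(X)^2+O(\Sigma_3|X|^2)\ge-C|X|^2\,\partial_s\alpha .
\]
By implicit differentiation, $\Hess\mathsf s(Y,Y)\le C|d\bt(Y)|^2$ for real vectors $Y$ tangent to $\MM$. This inequality passes to $y_c$. There the right side is unchanged when a multiple of $\partial_\alpha$ is added to $Y$. So $\partial_\alpha^2\mathsf s=0$ would force $d(\partial_\alpha\mathsf s)=0$, contrary to \eqref{ds} and the claim. Hence $\kappa'=\varpi^5\partial_\alpha^2\mathsf s\ne0$. It is negative because $\kappa\ge0$ on the backward orbit.
\end{proof}

Thus $\mathsf s$ has a nondegenerate maximum in $\alpha$. By Pringsheim's theorem its critical value is $s_c(p)$ for nearby real $p$. So $s_c$ extends holomorphically in $p$, and with $\epsilon=s_c(p)-s$ the function $\sqrt\epsilon$ is a coordinate on $\MM\cap\{N=0\}$. In this coordinate,
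\begin{equation}\label{genus0}
\alpha=\alpha_c-2K\sqrt\epsilon+O(\epsilon),\qquad \kappa^2\sim-2\kappa'\varpi\,\epsilon,\qquad K^2=-\frac{\varpi^5}{2\kappa'},
\end{equation}
where the coefficients are evaluated at $\epsilon=0$.

\subsection{The singularity in higher genus}

\begin{proposition}\label{higher}
For every $g$, the series $F_g$ converges on $\DD$. Near $\bt_c$, for $N=0$,
\begin{equation}\label{sing}
\partial_s^2F_g=\delta_{g,0}\,\alpha_c+\tfrac14\,\mathsf b_g\,(8K)^{1-g}\,\epsilon^{(1-5g)/2}\big(1+\sqrt\epsilon\,f_g(\sqrt\epsilon,p)\big),
\end{equation}
with $f_g$ holomorphic.
\end{proposition}

\begin{proof}
By \eqref{genus0} we may assume $g\ge1$. For $G=1$ and $Q=0$, the eigenvalues of $\UU$ are $N$, twice, and the critical values of the $N+P_i$. For small $Q>0$ the double eigenvalue splits, by Lemma \ref{eig}(ii). So the quantum cohomology is generically semisimple. For any $G$, the map $\bt\mapsto\HH e$ is locally invertible for small $Q$. Hence the eigenvalues of $\UU$ are generically local coordinates. In this proof $u_j$ runs over all of them, including $u$.

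We use Givental's formula \cite{Gi}, proved by Teleman \cite{Te}; see \cite{CI} for the formal and orbifold settings. Let $\Psi$ be the matrix of orthonormal eigenvectors $\psi_j$, and write $\partial\bt/\partial u_j=\kappa_j\psi_j$. Let $\mathcal S(z)=1+O(1/z)$ and $\Psi R(z)e^{\mathrm{diag}(u_j)/z}$ be the descendant solution and the homogeneous asymptotic solution of $z\,d=\CC$. Put
\[
\bq^0=\bt-ze+\sum_j\gamma_jz^j\omega,\qquad\bq=[\mathcal S\bq^0]_+,\qquad (R^{-1}\Psi^{-1}\bq)_j=\sum_{b\ge1}q_{j,b}z^b .
\]
The formula expresses each stable correlator as a finite sum over stable graphs, with vertices coloured by the indices $j$. An edge contributes a polynomial in the coefficients of $R$. A leg with insertion $\mathbf f$ contributes a coefficient of $R^{-1}\Psi^{-1}[\mathcal S\mathbf f]_+$. A vertex of colour $j$, genus $h$ and valence $m$ contributes
\begin{equation}\label{vertex}
\sum_{l\ge0}\frac{\kappa_j^{2-2h-m-l}}{l!}\Big\langle\tau_{b_1}\cdots\tau_{b_m}\Big(\sum_{b\ge2}q_{j,b}\tau_b\Big)^l\Big\rangle_h .
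\end{equation}
We have $\bq(0)=0$ and $d\bq=z^{-1}\CC\bq+d\bt$. It follows that
\begin{equation}\label{q}
\bq=-\sum_{m\ge1}\Big(z\sum_j\partial_{u_j}\Big)^m\bt,\qquad q_{j,1}=-\kappa_j,\qquad q_{j,2}=-\partial_{u_j}\kappa_j+O(\kappa_j).
\end{equation}

By Proposition \ref{GW}(i), $\partial_s^2F_g$ is $\langle\!\langle\omega,\omega\rangle\!\rangle_g$ plus correlators of genus $g'<g$ with between $1$ and $g-g'$ further insertions. These insertions are multiples of $[z^{-2b}\bq^0]_+$, $b\geq1$, and their legs involve only $[z^{-2b}\bq]_+$. So the formula continues $\partial_s^2F_g$ meromorphically to a neighbourhood of $\DD$, and to $\MM$.

Consider a hypersurface that is not invariant under $Z$. At its generic point the spectrum on $\psi^\perp$ is simple and the $u_j$ are coordinates, because both degeneracy loci are invariant by Lemma \ref{eig}(i). There $R$ is holomorphic, even if $u$ equals another eigenvalue. Indeed its off-diagonal entries are obtained recursively by differentiating along the $\partial_{u_j}$, and its diagonal entries by homogeneity. The $\kappa_j$ other than $\kappa$ do not vanish there, since $d\bt$ is invertible over $\DD$ and has a simple fold near $y_c$. Hence every polar hypersurface, other than $\kappa=0$, is invariant under $Z$.

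Suppose that $F_g$ ceased to converge along a ray at a point of $\DD$. By Pringsheim's theorem this point would be polar, and so would its backward orbit. But that orbit enters the domain of convergence of $F_g$, since all coordinates decrease. So $F_g$ converges on $\DD$. In the same way, by Lemma \ref{cont}, no invariant polar hypersurface passes through $y_c$.

It remains to find the pole along $\kappa=0$. In \eqref{vertex} we have $l\le3h-3+m$, so the order of the pole is at most the positive number $5h-5+2m$. Summed over the vertices of a graph of genus $g'$, these numbers give $5g'-5+2\,\#\text{legs}-\#\text{edges}$. The maximal order $5g-1$ is therefore reached only by a single vertex of genus $g$ and colour $u$, with two legs. By \eqref{q},
\[
\partial_s^2F_g=\mathsf b_g\,\varpi^2(-\kappa')^{3g-1}\kappa^{1-5g}\,(1+O(\kappa)).
\]
Substituting \eqref{genus0} gives \eqref{sing}.
\end{proof}

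\subsection{Extraction of coefficients (proof of Theorems \ref{main} and \ref{summed})}

Proposition \ref{mix} now applies in every genus. The lattice $\LL$ contains a vector with $n=1$, so $Q=\rho$ is the only singularity of $F_g$ on $|Q|=\rho$. The transfer theorem \cite[Ch.~VI]{FS}, applied to \eqref{sing}, gives
\begin{equation}\label{quasi}
[Q^n]F_g=\tfrac12\,t_g\,K^{1-g}\,n^{(5g-7)/2}\,e^{n\Lambda}\,\big(1+O(n^{-1/2})\big),\qquad\Lambda=-s_c(p),
\end{equation}
uniformly for $p$ in a complex neighbourhood of any positive point. This is the first assertion of Theorem \ref{summed}.

Regard $\Lambda$ as a function of $\log p$. It is convex, since $F_0$ has nonnegative coefficients. Let $\LL_0\subset\LL$ be the sublattice $n=0$, which has rank $D$. We claim that $\Lambda''(\theta,\theta)>0$ for every real $\theta$ that does not vanish on $\LL_0$. For the weights $pe^{i\varepsilon\theta}$, the singular point is
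\[
s=s_c-i\varepsilon\Lambda'(\theta)+\tfrac12\varepsilon^2\Lambda''(\theta,\theta)+O(\varepsilon^3).
\]
There the monomial of some generator of $\LL$ has argument of exact order $\varepsilon$. If $\Lambda''(\theta,\theta)$ vanished, the singular point would lie in the region of Proposition \ref{mix}(ii). This proves the claim.

For $x\in\overline\PP$ we have $0\le\mathsf r(x)\le\min(2,\deg G)$, so $u^{\mathsf r(x)}\le CG(u)$. By \eqref{bound},
\[
\Lambda-x\cdot\log p\ge-C\qquad\text{for all $p$ and all }x\in\overline\PP .
\]
If $G=1$, then by \eqref{RH} the left side is constant in the direction $(1-d/a_i)_{i,d}$, and we remove this direction by setting $p_1^{(1)}=1$. For $x\in\PP$ the function $\Lambda-x\cdot\log p$ is then coercive, with positive definite Hessian. It has a unique minimum point $p(x)$, which is real-analytic in $x$, and there $\Lambda'=x$. Let $S(x)$ be the minimum value.

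The multiplicity vectors of given degree and genus lie in one coset of $\LL_0$. We extract $H_{G,g}(\bmu)\,p_{\bmu}$ from $[Q^n]F_g$ by Fourier inversion on the dual torus of $\LL_0$, at $p=p(x(\bmu))$, as in \cite{BR}. Outside a neighbourhood of the trivial character, Proposition \ref{mix}(ii) continues $F_g$ across the whole circle $|Q|=\rho$, so the integrand is exponentially negligible. Near the trivial character we use \eqref{quasi} and Laplace's method. Since $(m_d^{(i)})=nx+O(1)$, we obtain
\begin{equation}
H_{G,g}(\bmu)\,p_{\bmu}\sim\frac{t_g\,K^{1-g}\,n^{(5g-7)/2}\,e^{n\Lambda}}{2\sqrt{(2\pi n)^D\det\Lambda''}},
\end{equation}
locally uniformly in $x$. The determinant is taken in a basis dual to a basis of $\LL_0$.

Finally $(m^{(i)}_d)=nx+(2-2g)\bv_0$ for a fixed real vector $\bv_0$, which is zero unless $G=1$. Theorem \ref{main} follows, with
\begin{equation}
B=\frac{p^{2\bv_0}}{K},\qquad A=\frac1{2B\sqrt{(2\pi)^D\det\Lambda''}} .
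\end{equation}
The definition of $S$ gives the second assertion of Theorem \ref{summed}. \qed

\section{Examples: classical and quantum weights}\label{sec:ex}

\begin{example}[Single Hurwitz numbers]
Let $G=e^z$ and $k=1$. Hurwitz's formula reads $H_{G,0}(\mu)=n^{\ell(\mu)-3}\prod_d(d^d/d!)^{m_d}/m_d!$. Stirling's formula gives the power $n^{-3-a/2}$, in agreement with $D=a-1$. It also gives
\[
S(x)=\sum_dx_d\Big(1+\log\frac{d^d}{d!\,x_d}\Big),\qquad t_0A(x)=\prod_d(2\pi x_d)^{-1/2}.
\]
\end{example}

\begin{example}[Double Hurwitz numbers]
Let $k=2$. The theorems cover the four classical weights of \cite{GH}, namely $e^z$, $1+z$, $(1+z)^m$ and $(1-z)^{-1}$. They also cover the quantum weights $\prod_{j\geq0}(1+q^jz)$ and $\prod_{j\geq0}(1-q^jz)^{-1}$ for $0<q<1$, and their products. When $\deg G\ge2$, the polytope $\PP$ is the whole product of two open simplices, and $D=a_1+a_2-2$.
\end{example}

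\begin{example}[Dessins with a given passport]
Let $G=1$ and $k=3$, with $1/a_1+1/a_2+1/a_3<1$. Take a passport that satisfies the Riemann--Hurwitz formula in genus $g$, with frequencies in a compact subset of $\PP$. The number of its dessins, each divided by the order of its automorphism group, is asymptotic to
\[
t_g\,A\,B^g\,n^{(5g-3-a_1-a_2-a_3)/2}\,e^{nS}.
\]
In particular, all such passports of large degree are realized.
\end{example}

\begin{remark}
The functions $A,B,S$ are determined by the critical point of the genus zero generating function, and we do not claim closed formulae for them in general. Theorem \ref{main} does not cover unbounded parts in the prescribed profiles, or the boundary of $\PP$. On the boundary, divisibility of the parts can force a covering to factor through an intermediate one.
\end{remark}

\end{document}
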